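# Complete relations for multiple L-values of levels $2^k$ and $2\cdot 3^k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $N=2^k$ and $N=2\cdot3^k$ we give explicit equations that cut the motivic Galois group out of Racinet's double shuffle group $\mathsf{DMR}_0^{\mu_N}$. Together with the double shuffle relations, they generate all relations among motivic multiple L-values of level $N$. For $N=2^k$, one extra equation suffices. We also prove that multiple L-values of level $N=2\cdot 3^k$ give all periods of mixed Tate motives over $\mathbb Z[\mu_N,1/6]$.

## 1. Introduction

Let $G=\mu_N$ and $\zeta=e^{2\pi i/N}$. The multiple L-values of level $N$ are the sums
$$\sum_{n_1>\dots>n_r>0}\frac{g_1^{n_1}\cdots g_r^{n_r}}{n_1^{k_1}\cdots n_r^{k_r}},\qquad g_i\in G .$$
Racinet [Rac] encoded their double shuffle relations in a group $\mathsf{DMR}_0^G$. Enriquez–Furusho [EF] and Yaddaden [Yad] studied this group through stabilizers of coproducts. It contains the image $\mathsf M$ of the unipotent motivic Galois group of $\mathbb Z[\zeta,1/N]$. The problem behind this theory is to find equations that define $\mathsf M$ exactly, and hence all motivic relations among multiple L-values.

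### Previous results

* **Level 1.** The associator relations are complete, by Brown's theorem [Br1] and OpenAI's proof of the Deligne–Drinfeld conjecture [OAI]; see also [Wil, ES].
* **Level 2.** Hirose and Sato [HS] proved that their confluence relations are complete. Hirose [Hi1] deduced the same for the cyclotomic Grothendieck–Teichmüller group.
* **Higher levels.** The double shuffle and distribution relations are already incomplete for $N=4$ in weight 3. Zhao [Zh] found missing relations at many levels by computation. To my knowledge, no complete system was known for any $N>2$.
* **Faithfulness.** The motivic Galois group maps isomorphically onto $\mathsf M$ for $N=1$ [Br1], for $N=2,3,4,8$ [Del], and for all powers of 2 or 3 [Hi2]. Deligne's theorem for $N=6$ concerns the smaller category of unramified motives.

### The equations

Let $\Pi$ be the $\mathbb Q$-scheme of group-like series in the letters $x_0$ and $x_g$ $(g\in G)$. Write $(\Phi|w)$ for the coefficient of a word $w$. For $S\subset G$, let $\Phi_S$ be obtained by setting $x_g=0$ for $g\in G\setminus S$.

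A *weighting* is a subset $S\subset G$ with a function $d:S\to\mathbb Z_{\ge0}$. Put $S_j=d^{-1}(j)$. Let $\Sigma$ be the set of complex numbers $g$ that solve one of the equations
$$g^{d(h)}=h\quad(d(h)>0),\qquad\qquad g^{d(h)-d(h')}=h/h'\quad(d(h)>d(h')),$$
with $h,h'\in S$. The weighting is *admissible* if $\Sigma\subset G$. There are finitely many admissible weightings.

We define operators on series in $x_0$ and $x_h$ $(h\in S)$. Let $L_y$ be left multiplication by $y$. Let $t_{h,h'}$ be the derivation with $x_h\mapsto[x_h,x_{h'}]$ and $x_{h'}\mapsto[x_{h'},x_h]$ that kills the other letters. For $g\in G$ put
$$\nabla_g=\sum_{\substack{d(h)>0\\ g^{d(h)}=h}}L_{x_h}+\sum_{\substack{d(h)>d(h')\\ g^{d(h)-d(h')}=h/h'}}t_{h,h'} .$$
Let $\nabla_0$ be the derivation with $\nabla_0x_0=0$ and
$$\nabla_0x_h=\Big[d(h)x_0-\sum_{d(h')<d(h)}\big(d(h)-d(h')\big)x_{h'},\;x_h\Big].$$
Write $\Phi(\nabla)$ for the operator obtained by substituting $x_i\mapsto\nabla_i$ in $\Phi$. The *confluence equation* of an admissible weighting is
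$$\Phi(\nabla)\big(\Phi_{S_0}\big)=e^{c(\Phi)x_1}\,\Phi_S. \tag{C}$$
Here $c(\Phi)=\sum_{g^{d(1)}=1,\,g\ne1}(\Phi|x_g)$ if $1\in S$ and $d(1)>0$, and $c(\Phi)=0$ otherwise.

Constant weightings give the distribution relations. For even $N$, the *doubling weighting* has $S=G$, with $d=2$ on squares and $d=1$ on non-squares. For example, when $N=2$, the coefficient of $x_{-1}x_1$ in its equation reads
$$\int_0^1\frac{\log(1-t)}{1+t}\,dt=\tfrac12\log^22-\mathrm{Li}_2(1)-\mathrm{Li}_2(-1).$$

### Results

**Theorem A.** *Let $N=2^k$ or $N=2\cdot3^k$, with $k\ge1$.*

1. *$\mathsf M$ is the subscheme of $\mathsf{DMR}_0^G$ defined by the equations* (C).
2. *The double shuffle relations and the equations* (C) *generate the ideal of all relations among motivic multiple L-values of level $N$.*
3. *If $N=2^k$, both statements hold with only the equation of the doubling weighting.*

**Theorem B.** *For $N=2\cdot3^k$, the motivic Galois group of $\mathbb Z[\zeta,1/6]$ acts faithfully on the motivic torsor of paths from $0$ to $1$ in $\mathbb G_m\setminus\mu_N$. Hence every period of a mixed Tate motive over this ring is a $\mathbb Q(\zeta)[1/2\pi i]$-linear combination of multiple L-values of level $N$.*

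Values of level dividing $N$ are values of level $N$. So Theorem A also accounts for every motivic relation of level $3^k$, and it covers all of Deligne's levels $2,3,4,6,8$. We make no claim about other levels. We also do not decide whether double shuffle alone suffices at level 1.

The idea of moving punctures at different speeds comes from [HS], and is related to the generalized doubling relations of [BBV]. Reducing depth-graded objects modulo $p$ and filtering by an augmentation ideal comes from [Del, Hi2], where it gives lower bounds. The new point is the matching upper bound in §§5–6.

## 2. Background

From now on, $N$ is as in Theorem A. Put $\omega_0=dt/t$ and $\omega_g=g\,dt/(1-gt)$. A *path* runs from the tangent vector $1$ at $0$ to the tangent vector $-1$ at $1$, avoiding the poles of the forms in use. Its holonomy $\Phi_\gamma$ is defined by
$$dH=\Big(\sum_i x_i\omega_i\Big)H,\qquad H\sim t^{x_0}\ \text{at }0,\qquad H\sim(1-t)^{-x_1}\Phi_\gamma\ \text{at }1 .$$
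The coefficients of the holonomy of the straight path are the regularized multiple L-values.

**Double shuffle** [Rac; Yad, §1]. Let $\pi$ kill the words ending in $x_0$ and send
$$x_0^{k_1-1}x_{g_1}\cdots x_0^{k_r-1}x_{g_r}\longmapsto y_{k_1,g_1}\,y_{k_2,g_2/g_1}\cdots y_{k_r,g_r/g_{r-1}} .$$
The double shuffle relations on $\Phi\in\Pi$ are the following.

* $(\Phi|x_0)=(\Phi|x_1)=0$.
* The series $\exp\big(\sum_{n\ge2}\frac{(-1)^{n-1}}n(\Phi|x_0^{n-1}x_1)y_{1,1}^n\big)\pi(\Phi)$ is group-like for the coproduct
$$y_{n,g}\mapsto y_{n,g}\otimes1+1\otimes y_{n,g}+\sum_{0<i<n,\ h\in G}y_{i,h}\otimes y_{n-i,g/h}.$$
* $(N-2)(\Phi|x_{\zeta^j}-x_{\zeta^{-j}})=(N-2j)(\Phi|x_\zeta-x_{\zeta^{-1}})$ for $0<j<N$.

Put $\varpi=(\Phi|x_\zeta-x_{\zeta^{-1}})$ if $N>2$, and $\varpi=(\Phi|x_0x_1)$ if $N=2$. Then $\mathsf{DMR}_0^G$ is the locus $\varpi=0$. Its Lie algebra $\mathfrak{dmr}_0$ has the bracket
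$$\{\varphi,\varphi'\}=d_\varphi\varphi'-d_{\varphi'}\varphi+[\varphi,\varphi'].$$
Here $d_\varphi$ is the derivation with $x_0\mapsto0$ and $x_g\mapsto[x_g,\varphi|_{x_h\mapsto x_{gh}}]$. By [Rac, §3.3], its elements satisfy
$$(\psi|x_0^{n-1}x_{g^{-1}})=(-1)^{n-1}(\psi|x_0^{n-1}x_g). \tag{1}$$

**Motives.** We use the following known facts.

**(M1)** [DG, §§1–5] For $S\subset G$, the scheme $\Pi_S$ of group-like series in $x_0$ and $x_h$ $(h\in S)$ is the canonical realization of a path torsor in mixed Tate motives over $\mathbb Z[\zeta,1/N]$. The unipotent Galois group $U$ has a free Lie algebra with $r_n$ generators in weight $n$:

| $N$ | $r_n$ |
|---|---|
| $2$ | $1$ for odd $n$, $0$ for even $n$ |
| $2^k\ge4$ | $N/4$ |
| $2\cdot3^k$ | $N/6+\delta_{n,1}$ |

The map $u\mapsto u\cdot1$ is a homomorphism onto $\mathsf M\subset\Pi$. We write $\mathfrak m$ for the graded Lie algebra of $\mathsf M$, and $\lambda_n=\dim(\operatorname{Lie}U)_n$.

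**(M2)** [DG, Prop. 2.14] The Hodge realization of mixed Tate motives over a number field, taken at all complex embeddings, is fully faithful.

**(M3)** [DG, Thm. 6.8] The *depth* of a word is its number of letters other than $x_0$. The depth-one parts of the elements of $\mathfrak m_n$ form a space of dimension $r_n$. (For our $N$, the numbers $1-g$ span $\mathbb Z[\zeta,1/N]^\times\otimes\mathbb Q$.)

**(M4)** [Go2; Rac; Br2] The algebra $\mathcal H$ of motivic multiple L-values is a graded integral domain, with surjections $\mathcal O(\Pi)\to\mathcal H\to\mathcal O(\mathsf M)$. The double shuffle relations hold in $\mathcal H$, and $\mathsf M\subset\mathsf{DMR}_0^G$.

## 3. The equations are motivic

**Proposition 1.** *Each equation* (C) *holds in $\mathcal H$, and hence on $\mathsf M$.*

*Proof.* Put $p_0=0$, $d(0)=0$ and $e_0=x_0$. For $h\in S$, put $p_h=h^{-1}z^{-d(h)}$ and $e_h=-x_h$.

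Fix a path $\delta$ avoiding the punctures indexed by $S_0$. For small $z$, let $F(z)$ be the holonomy of $\sum_i e_i\,dt/(t-p_i)$ along $\delta$. It is holomorphic at $z=0$, and $F(0)=\Phi_\delta\in\Pi_{S_0}$.

We use the differential formula for iterated integrals [Go1, Thm. 2.1], with the convention $d\log0=0$:
$$dI(a_0;a_1,\dots,a_n;a_{n+1})=\sum_i I(a_0;\dots\widehat{a_i}\dots;a_{n+1})\,\big(d\log(a_{i+1}-a_i)-d\log(a_i-a_{i-1})\big).$$
In generating series it reads
$$dF=\sum_{h}\big(d\log(1-p_h)\,e_hF-d\log(p_h)\,Fe_h\big)+\sum_{\{i,j\}}d\log(p_i-p_j)\,s_{ij}F,$$
where $s_{ij}$ is the derivation with $e_i\mapsto[e_i,e_j]$ and $e_j\mapsto[e_j,e_i]$.

Factor $1-p_h$ and $p_i-p_j$ as functions of $z$. By admissibility, only the forms $\omega_0(z)$ and $\omega_g(z)$ with $g\in G$ occur. The coefficient of $\omega_g$ is $\nabla_g$. The coefficient of $\omega_0$ is
$$-\sum_h d(h)\operatorname{ad}e_h-\sum_{\{i,j\}}\max(d(i),d(j))\,s_{ij}=\nabla_0 .$$
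Since $\nabla_0F(0)=0$, it follows that $F(z)=H(z)(\nabla)(\Phi_\delta)$.

Now continue $z$ along a path $\gamma$ avoiding $\mu_N$. The moving punctures meet neither each other nor the fixed punctures and endpoints. So $F(z)$ remains the holonomy of a path, carried along by an isotopy.

If $1\in S$ and $d(1)>0$, then $F(z)\sim(1-z^{d(1)})^{-x_1}\Phi_{\delta'}$ at the end of $\gamma$, for a path $\delta'$ avoiding the punctures indexed by $S$. In this case $\nabla_1=L_{x_1}$, so
$$\Phi_\gamma(\nabla)(\Phi_\delta)=d(1)^{-x_1}\Phi_{\delta'},\qquad c(\Phi_\gamma)\in-\log d(1)+2\pi i\mathbb Z .$$
Otherwise $z=1$ is a regular point, and $\Phi_\gamma(\nabla)(\Phi_\delta)=\Phi_{\delta'}$.

In both cases, the map
$$D(\Phi,\Psi)=e^{-c(\Phi)x_1}\,\Phi(\nabla)(\Psi)$$
sends pairs of holonomies to holonomies. It sends the pair of straight paths to the straight path.

Holonomies are Zariski dense and define the Betti rational structure. So $D$ is a morphism $\Pi\times\Pi_{S_0}\to\Pi_S$ that preserves this structure. The same argument applies to every embedding of $\mathbb Q(\zeta)$. Also, $D$ is graded and defined over $\mathbb Q$. By (M2), it is motivic. Evaluating it on the straight paths gives (C) in $\mathcal H$. ∎

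Let $\mathfrak g\subset\mathfrak{dmr}_0$ be the graded subspace defined by the linearized equations
$$\psi(\nabla)(1)+\psi_{S_0}=\psi_S+c(\psi)x_1 .$$
When $N=2^k$ we impose only the doubling weighting. By Proposition 1, $\mathfrak m\subset\mathfrak g$. We will prove
$$\dim\mathfrak g_n\le\lambda_n\le\dim\mathfrak m_n .$$

## 4. The equations in lowest depth

### 4.1 Notation

Elements of $\mathfrak g$ are Lie polynomials in the free letters $x_{g,l}=(\operatorname{ad}x_0)^lx_g$. For a *point* $u=(g,t)$, with $t$ a formal variable, put
$$x(u)=\sum_l x_{g,l}\,t^l/l! .$$
Add points by $(g,t)+(g',t')=(gg',t+t')$, and write $u\in S$ if $g\in S$. The *coefficients* of a series are those of $t^l/l!$. If $A(u)$ is a series of this kind, $\psi(A(u))$ denotes the result of substituting its coefficients for those of $x(u)$.

Identify $x_{\zeta^j,l}$ with $\xi^ja^l$ in $R=\mathbb Z[\xi,a]/(\xi^N-1)$. Words of depth $r$ then form a basis of $R^{\otimes r}$. An integer matrix $M$ with rows $\ell_1,\dots,\ell_r$ defines the linear map
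$$M_*:\ x(u_1)\cdots x(u_r)\longmapsto x(\ell_1(u))\cdots x(\ell_r(u)).$$
This is the ring homomorphism $\xi_j\mapsto\prod_i\xi_i^{M_{ij}}$, $a_j\mapsto\sum_iM_{ij}a_i$. For a fixed $\psi$ of depth $r$, we write $\langle\ell_1,\dots,\ell_r\rangle=M_*\psi$. An identity between such symbols remains true after a common linear change of their entries.

### 4.2 The equations

The depth-preserving part of $\nabla_0$ is the derivation $\partial:x_h\mapsto d(h)[x_0,x_h]$. For $u=(g,t)$, put $\nabla(u)=e^{t\partial}\nabla_ge^{-t\partial}$. Explicitly,
$$\nabla(u)=\sum_{j>0,\ ju\in S_j}L_{x(ju)}+\sum_{i<j}T_{ij}\big((j-i)u\big).$$
Whenever $v\in S_i$ and $v+w\in S_j$, the derivation $T_{ij}(w)$ sends
$$x(v)\mapsto[x(v),x(v+w)],\qquad x(v+w)\mapsto[x(v+w),x(v)].$$
It kills the other letters.

Suppose that $\psi$ is the lowest-depth part of an element of $\mathfrak g_n$, and has depth $r\ge2$. Then
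$$\langle u_1,u_2-u_1,\dots,u_r-u_{r-1}\rangle\ \text{ is a Lie polynomial}, \tag{2}$$
$$\psi(\nabla(u))(1)=\psi_S-\psi_{S_0}. \tag{3}$$
Indeed, the element in (2) is $\pi(\psi)$ with its letters renamed, and the letters $y_{n,g}$ are primitive modulo higher depth. The correction term vanishes because $r\ge2$.

Let $\mathcal L_{n,r}$ be the space of rational Lie polynomials of weight $n$ and depth $r\ge 2$ that satisfy (2), and satisfy (3) for the weightings imposed.

### 4.3 Two symmetries

A Lie polynomial $\varphi$ of length $r$ is orthogonal to nontrivial shuffles. For words $\mathbf p,\mathbf q$ and a letter $c$, it satisfies
$$\big(\varphi\,\big|\,(\mathbf p\,ш\,\mathbf q)\,c\big)=(-1)^{|\mathbf q|}\,(\varphi\,|\,\mathbf p\,c\,\mathbf q^{\rm rev}). \tag{4}$$
It suffices to check (4) on multilinear elements $[w_1,[w_2,\dots,[w_{r-1},c]\dots]]$, where it follows by expansion. In particular, reversal multiplies $\varphi$ by $(-1)^{r-1}$. So inside a symbol $\langle\cdots\rangle$ we may substitute $u_j\leftrightarrow u_{r+1-j}$, at the cost of this sign.

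The next lemma is the dihedral symmetry of [Go1, Go2]. We include a proof.

**Lemma 2.** *For $\psi\in\mathcal L_{n,r}$,*
$$\langle u_2-u_1,\dots,u_r-u_1,u_1\rangle=\langle u_1,\dots,u_{r-1},-u_r\rangle,\qquad\langle-u_1,\dots,-u_r\rangle=\psi .$$

*Proof.* Put $u_0=0$ and $v_i=u_{i+1}-u_i$. For $0\le i<r$, put
$$B_i=\langle u_1,\dots,u_i,\ u_{i+2}-v_i,\dots,u_r-v_i,\ v_i\rangle .$$
The element (2) is orthogonal to shuffles with a single letter. Taking partial sums of the other entries turns this into $\sum_iB_i=0$.

Let $\theta(y_1,\dots,y_{r-1},v)=(y_{r-1}+v,\dots,y_1+v,-v)$. Reversal gives $\theta_*B_i=(-1)^{r-1}B_{r-i}$ for $i\ge1$. Hence $\theta_*B_0=(-1)^{r-1}B_0$. On the other hand,
$$\theta_*B_0=\langle u_r,\dots,u_2,-u_1\rangle=(-1)^{r-1}\langle u_1,\dots,u_{r-1},-u_r\rangle .$$
This proves the first identity.

Now reverse the Lie polynomial (2), take partial sums, and substitute $u_j\leftrightarrow u_{r+1-j}$. This gives $\langle u_1-u_2,\dots,u_1-u_r,u_1\rangle=\psi$. Thus $B_0=\langle-u_1,\dots,-u_{r-1},u_r\rangle$. Comparing with the first identity gives the second. ∎

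### 4.4 A filtration

Put $(p,b)=(2,2)$ if $N=2^k$, and $(p,b)=(3,6)$ if $N=2\cdot3^k$. The *class* of a point is its image in $G/G^b=\mathbb Z/b$, where $\zeta\mapsto1$. Put $C_0=G^p$, $C_1=\zeta G^p$ and $\eta=\xi^b-1$.

* If $N>2$, we work in $\mathbb F_p\otimes R^{\otimes r}$ with the ideal $\mathfrak a=(\eta_1,\dots,\eta_r)$.
* If $N=2$, we work in $\mathbb Z_{(2)}\otimes R^{\otimes r}$ with the ideal $\mathfrak a=(2)$.

The *order* of an element is the largest $m$ such that it lies in $\mathfrak a^m$. The maps $M_*$ do not lower the order. Neither do the projections onto words whose letters have prescribed classes.

**Lemma 3.** *For integer matrices $M,E,E'$, the operator $(M+bE)_*-M_*$ raises the order by at least one. The operator*
$$(M+bE+bE')_*-(M+bE)_*-(M+bE')_*+M_*$$
*raises it by at least two.*

*Proof.* Let $\alpha,\beta:R^{\otimes r}\to R^{\otimes r}\otimes R^{\otimes r}$ be induced by $u\mapsto(u,bu)$ and $u\mapsto(u,0)$. In each variable,
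$$\alpha(\xi)=\xi\otimes(1+\eta),\qquad\alpha(a)=a\otimes1+b(1\otimes a),$$
$$\alpha(\eta)=\eta\otimes1+\xi^b\otimes\big((1+\eta)^b-1\big).$$
Since $p\mid b$, the homomorphisms $\alpha$ and $\beta$ agree on the associated graded rings. So $\alpha-\beta$ raises the order.

The first operator is $\alpha-\beta$ followed by the map induced by $(u,u')\mapsto Mu+Eu'$. The second is obtained in the same way, applying $\alpha-\beta$ twice in the variable $u$. ∎

Expanding $\nabla(u_1)\cdots\nabla(u_r)(1)$ gives a signed sum of words whose arguments are integer linear forms in the $u_i$. If each $S_j$ is a union of classes, the list of words depends only on the classes of the $u_i$. This has two consequences.

* **(F1)** The order of $\psi(\nabla(u))(1)$ is at least the order of $\psi_\Sigma$.
* **(F2)** If $\psi\in\mathfrak a^m$, then changing the integer multipliers of $u$ in $\nabla(u)$ by multiples of $b$ does not change $\psi(\nabla(u))(1)$ modulo $\mathfrak a^{m+1}$.

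Statement (F2) applies equally to other operators built from such left multiplications and derivations.

### 4.5 The main estimate

Let $\mathfrak w$ be the Lie algebra over $\mathbb F_p$, under the ordinary commutator, generated by the following elements.

* For $N=2$: the letters $\xi a^l$ with $l$ even.
* For $N=2^k\ge4$: the letters $\xi\eta^ja^l$ with $j<N/2$ odd and $l\ge0$.
* For $N=2\cdot3^k$: the coefficients of $(\operatorname{ad}x(u+\varepsilon))^jx(u)$, with $j\ge0$ and $u$ of class 4. Here $\varepsilon=(-1,0)$, which has class 3.

In the first two cases $\dim\mathfrak w_n=\lambda_n$. In the third case $\dim\mathfrak w_n\le\lambda_n-\delta_{n,1}$, by Lazard elimination of one weight-one generator of $\operatorname{Lie}U$.

**Proposition 4.** *Let $\psi\in\mathcal L_{n,r}$ have integer coefficients, not all divisible by $p$. Let $m$ be its order, and put $f=\psi_{C_1}$. Then $f\notin\mathfrak a^{m+1}$, and $f$ is congruent modulo $\mathfrak a^{m+1}$ to an element of $\mathfrak w$.*

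The reduction modulo $p$ of the lattice of integral elements has dimension $\dim\mathcal L_{n,r}$. Proposition 4 embeds its associated graded space into that of $\mathfrak w_{n,r}$. (For $N=2$ we always have $m=0$.) Hence
$$\dim\mathcal L_{n,r}\le\dim\mathfrak w_{n,r}\qquad(r\ge2). \tag{5}$$

The proof uses an auxiliary Lie algebra. Put $X(v)=x(v)$ if $v$ has class $p-1$, and $Z(w)=x(w)$ if $w\in C_0$. Introduce new letters $Y(u)$ for $u\in C_1$. All three series are zero outside these sets. Let
$$\mathfrak b=\operatorname{Lie}(X,Z)\rtimes\operatorname{Lie}(Y)$$
be the semidirect product of free Lie algebras given by
$$[Y(u),X(v)]=[X(v),Z(u+v)],\qquad[Y(u),Z(w)]=[Z(w),X(w-u)]. \tag{6}$$
Any operators satisfying (6) define a representation of $\mathfrak b$.

Take the weighting with $d=p-1$ on the class $p-1$ and $d=p$ on $C_0$. It is admissible, and for $p=2$ it is the doubling weighting. Its equation (3) is the $\operatorname{Lie}(X,Z)$-component of the following identity in $\mathfrak b$:
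$$\psi\big(Y(u)+X((p-1)u)+Z(pu)\big)=\psi\big(X(u)+Z(u)\big)+\psi\big(Y(u)\big). \tag{7}$$
The $\operatorname{Lie}(Y)$-components agree trivially, so (7) holds.

## 5. Proof of Proposition 4 for $N=2^k$

Call a point even or odd according to its class.

**Step 1: $f\notin\mathfrak a^{m+1}$.** Write $T=T_{12}$. Then
$$\nabla(u)=L_{X(u)}+T(u)+L_{x(2u)},$$
and the first two terms vanish for even $u$. By (F2), we may replace this operator by $L_{X(u)}+T(-u)+L_{x(0)}$, where $x(0)=x_1$.

For odd $u$ we have $T(-u)x(0)=[x(0),x(u)]$. So $L_{x(0)}$ commutes with $L_{X(u)}+T(-u)$. A central term drops out of a Lie polynomial of length at least two. Thus (3) gives
$$\psi\equiv f\big(L_{X(u)}+T(-u)\big)(1)\pmod{\mathfrak a^{m+1}} .$$
If $f$ were in $\mathfrak a^{m+1}$, then $\psi$ would be too, a contradiction.

**Step 2: a relation for the last letter.** Consider the space spanned by words in the odd letters $x(u)$, each optionally followed by one marked odd letter $[v]$. Let $Y(u)$ act by left multiplication by $x(u)$. Let $X(v)$ send $1$ to $[v]$ and kill all other words. For unmarked words $\mathbf w$, put
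$$Z(w)1=0,\qquad Z(w)\big(\mathbf w\,x(u)\big)=\mathbf w\,x(u)[w-u],\qquad Z(w)\big(\mathbf w[v]\big)=-\mathbf w\,x(w-v)[v].$$
Both sides of each relation (6) kill nonempty words. On $1$, both sides of the first relation give $x(u)[v]$, and both sides of the second give $-x(u)[w-u]$. So this is a $\mathfrak b$-module.

Apply (7) to $1$ and keep the marked words. We regard them as elements of $R^{\otimes r}$ with all letters odd. For the rest of this section, every symbol $\langle\cdots\rangle$ is projected onto such words.

On the right side of (7), only products $Z\cdots ZX$ contribute. After reversal they give $\langle u_2-u_1,\dots,u_r-u_1,u_1\rangle$. By Lemma 2, this equals $\langle u_1,\dots,u_{r-1},-u_r\rangle$.

On the left side, the rightmost factor must be $X(c)$ or $Y(c)$. Among the other factors, let the $Y$'s spell the word $\mathbf p$, and let the $Z$'s be $Z(2q_1),\dots,Z(2q_j)$ from left to right. The two cases give, respectively,
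$$(-1)^j\,\mathbf p\,x(2q_j-v)\cdots x(2q_1-v)[v]\qquad\text{with }v=c,$$
$$(-1)^{j-1}\,\mathbf p\,x(2q_j-v)\cdots x(2q_1-v)[v]\qquad\text{with }v=2q_j-c,\ j\ge1 .$$
Sum over the interleavings using (4), and put
$$E_i(v)=\langle u_1,\dots,u_{i-1},\ 2u_{i+1}-v,\dots,2u_r-v,\ v\rangle .$$
The term with $j=0$ is $f$. We obtain
$$\Theta:=\langle u_1,\dots,u_{r-1},-u_r\rangle-\langle u_1,\dots,u_r\rangle=\sum_{i=1}^{r-1}\big(E_i(u_i)-E_i(2u_{i+1}-u_i)\big). \tag{8}$$

**Step 3: $\Theta\in\mathfrak a^{m+2}$.** Let $\kappa(y_1,\dots,y_r)=(y_1,\dots,y_{r-1},-y_{r-1})$. Since $\kappa$ ignores $y_r$, the definition of $\Theta$ gives $\kappa_*\Theta=0$.

The two matrices in the $i$-th summand of (8) have the form $M$ and $M+2E$. Both act on the part of $\psi$ in which $u_1,\dots,u_i$ are odd. In both, $\kappa$ replaces the last entry $v$ by $v-2u_r$.

So $1-\kappa_*$ turns each summand into a second difference, as in Lemma 3. Therefore $\Theta=(1-\kappa_*)\Theta\in\mathfrak a^{m+2}$.

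**Step 4: conclusion.** Let $\iota=(-1)_*$ on $R$. Then $\Theta$ is obtained from $f$ by applying $\iota-1$ to the last letter.

If $N\ge4$, the odd letters have the basis $\xi\eta^ja^l$ with $0\le j<N/2$. Modulo 2,
$$(\iota-1)\,\xi\eta^ja^l=\xi\eta^j\big((1+\eta)^{-j-1}-1\big)a^l\equiv(j+1)\,\xi\eta^{j+1}a^l\pmod{\eta^{j+2}} .$$
For even $j$ we have $j+1<N/2$, so these images are linearly independent. Let $f_m$ be the part of $f$ of total degree $m$ in the $\eta_i$. By Step 3, no word of $f_m$ ends in a letter with even $j$.

If $N=2$, then $\iota-1$ multiplies $\xi a^l$ by $-2$ for odd $l$, and by $0$ for even $l$. Step 3 says that $4\mid\Theta$. So no word of $f_0=f\bmod2$ ends in a letter with odd $l$.

In both cases $f_m$ is a Lie polynomial. By (4), a letter that never occurs last does not occur at all. Hence $f_m\in\mathfrak w$. ∎

## 6. Proof of Proposition 4 for $N=2\cdot3^k$

We name unions of classes by their residues modulo 6. Thus $C_0=\{0,3\}$ and $C_1=\{1,4\}$. Call a union of classes $S$ *small* if $\psi_S\in\mathfrak a^{m+1}$. A union of classes contained in a small set is small.

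**Step 1: $C_0$ is small.** The weighting $d=3$ on $C_0$ gives $\psi_{C_0}=3_*\psi$. Modulo 3, the map $3_*$ sends $a_i\mapsto0$ and $\eta_i\mapsto\eta_i^3$. This proves the claim unless $n=r$ and $m=0$.

In that remaining case, iterating the relation gives $(3^k)_*\psi=\psi_{\mu_2}$. Since $3^k\equiv3\pmod 6$, we have $\psi_{C_0}\equiv\psi_{\mu_2}\pmod{\mathfrak a}$.

The polynomial $\psi_{\mu_2}$ satisfies (2) at level 2. It also satisfies (3) for the doubling weighting of $\mu_2$, because that weighting is admissible at level $N$. At level 2, $\mathfrak w$ has only one generator of weight one, so $\mathfrak w_{r,r}=0$. By (5) for $N=2$, we get $\psi_{\mu_2}=0$ over $\mathbb Q$.

**Step 2: $f\notin\mathfrak a^{m+1}$.** Suppose that $\{1,4\}$ is small. By Lemma 2, so is $\{2,5\}$. By (3) and (F1), a set $S$ is small whenever $\Sigma$ and $S_0$ are small. Apply this to the following weightings, in order.

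| $d=0$ | $d=1$ | $d=2$ | $\Sigma$ | set shown to be small |
|---|---|---|---|---|
| 0 | 1, 4 | 2 | 1, 4 | $\{0,1,2,4\}$ |
| 3 | 5 | | 2, 5 | $\{3,5\}$ |
| 3, 5 | 1 | | 1, 2, 4 | $\{1,3,5\}$ |
| 0, 2, 4 | 1, 3, 5 | | 1, 3, 5 | $G$ |

All four are admissible, because square roots are taken only of elements of class 2. The last row contradicts the definition of $m$.

**Step 3: $f\in\mathfrak w+\mathfrak a^{m+1}$.** The weighting with $d=1$ on $\{2\}$ and $d=0$ on $\{0,3\}$ gives the following identity in $\mathfrak b$:
$$\psi\big(X(u)+Y(-u)\big)=\psi\big(X(u)+Z(u)\big)-\psi\big(Z(u)\big)+\psi\big(Y(-u)\big).$$
By Lemma 2, we may replace $u$ by $-u$ in any one term. Combining with (7), we get
$$\psi\big(Y(u)+X(2u)+Z(3u)\big)=f\big(Y(u)+X(-u)\big)+\psi\big(Z(u)\big). \tag{9}$$

Let $\mathfrak b$ act on the free associative algebra on the letters $X$ and $Y$. These letters act by left multiplication, and $Z(w)$ acts by the derivation
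$$Y(u)\mapsto[Y(u),X(w-u)],\qquad X(v)\mapsto[X(v),Y(w-v)].$$
The relations (6) follow from $[Z,L_y]=L_{Z(y)}$.

Apply (9) to $1$. By (F2), we may replace the multipliers $2,3$ by $3^k-1,\,3^k$. This gives
$$f\big(Y(u)+X(-u)\big)\equiv\psi\big(Y(u)+X((3^k-1)u)+Z(3^ku)\big)(1)\pmod{\mathfrak a^{m+1}}. \tag{10}$$
Modulo 3, multiplication by $3^k$ acts as the projection onto $\{0,\varepsilon\}$.

For $u$ of class 4, write
$$P=Y(u),\qquad Q=Y(u+\varepsilon),\qquad W=X(-u).$$
On the right side of (10), the series $x(u)$ is replaced by $P+W+Z(0)$, and $x(u+\varepsilon)$ is replaced by $Q+W+Z(\varepsilon)$. Every other series is replaced by $Z(0)$ or $Z(\varepsilon)$. These two derivations do not change the point $u$:
$$Z(0):\ P\mapsto[P,W],\quad Q\mapsto0,\quad W\mapsto[W,P];$$
$$Z(\varepsilon):\ P\mapsto0,\quad Q\mapsto[Q,W],\quad W\mapsto[W,Q].$$

Let $\mathfrak s$ be the Lie algebra generated by the coefficients of $P+W$, of $Q+W$, and of all Lie monomials of length at least two in $P,Q,W$ taken at a common point $u$. It is stable under $Z(0)$ and $Z(\varepsilon)$. So it contains the right side of (10).

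Now apply the filtration-preserving homomorphism
$$P\mapsto x(u)+x(u+\varepsilon),\qquad Q\mapsto x(u+\varepsilon),\qquad W\mapsto-x(u+\varepsilon).$$
It sends $P+W$ to $x(u)$ and $Q$ to $x(u+\varepsilon)$, so it sends the left side of (10) to $f$. It kills $Q+W$. Finally, every Lie monomial of length at least two in two letters $x,x'$ is a Lie polynomial in the elements $(\operatorname{ad}x')^jx$. So it maps $\mathfrak s$ into $\mathfrak w$. ∎

## 7. Depth one and the lower bound

Let $\varphi=\sum_gc_gx_{g,n-1}$ be the depth-one part of an element of $\mathfrak g_n$. It satisfies (1), and $c_1=0$ if $n=1$. For each prime $q\mid N$, it also satisfies
$$c_h=q^{n-1}\sum_{g^q=h}c_g\qquad\big(h\in G^q,\ (n,h)\ne(1,1)\big). \tag{11}$$
For $N=2^k$, this comes from the doubling weighting. For $N=2\cdot3^k$, it comes from the weighting $d=q$ on $G^q$.

If $N=2^k$, then (11) determines $\varphi$ from its odd part, and that part is constrained by (1).

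If $N=2\cdot3^k$, then $\varphi$ is determined by its class-4 part, together with $c_{-1}$ when $n=1$. Indeed, (1) gives class 2. Then (11) with $q=3$ gives class 0, and (11) with $q=2$ gives the odd classes.

In both cases these $\varphi$ span a space of dimension at most $r_n$. Together with (5), this gives
$$\dim\mathfrak g_n\le\lambda_n. \tag{12}$$
Moreover, (M3) shows that every choice of the determining data occurs for an element of $\mathfrak m_n$.

**Proposition 5.** $\dim\mathfrak m_n\ge\lambda_n$.

*Proof.* The bracket $\{\,,\}$ is homogeneous for depth. So it suffices to show that the depth-one parts generate a free Lie algebra under this bracket. We check linear independence on leading terms modulo $p$.

We have $d_\varphi x(u)=[x(u),\varphi|_{x(v)\mapsto x(u+v)}]$. Hence the order of a bracket is at least the sum of the orders, and
$$\{\varphi,\varphi'\}_{C_0}=\{\varphi_{C_0},\varphi'_{C_0}\},$$
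$$\{\varphi,\varphi'\}_{C_1}=[\varphi_{C_1},\varphi'_{C_1}]+d_{\varphi_{C_0}}\varphi'_{C_1}-d_{\varphi'_{C_0}}\varphi_{C_1}. \tag{13}$$
Say that $\varphi$ has *type $i$* if $\varphi\in\mathfrak a^i$ and $\varphi_{C_0}\in\mathfrak a^{i+1}$. Its *symbol* is then $\varphi_{C_1}\bmod\mathfrak a^{i+1}$. By (13), types add under $\{\,,\}$, and the symbol of a bracket is the ordinary commutator of the symbols.

*Case $N=2$.* For odd $n$, choose the odd part $\xi a^{n-1}$. By (11), the even part vanishes modulo 2. These elements have type 0, and their symbols are free generators.

*Case $N=2^k\ge4$.* For odd $j<N/2$, choose an integral odd part that satisfies (1) and is congruent to $(\xi+\xi^{-1})^ja^{n-1}$ modulo 2.

If $n\ge2$, the even part vanishes modulo 2. If $n=1$, it is the sum of the images of the odd part under $(2^s)_*$ for $0<s<k$, so it has order at least $2j$. Thus the element has type $j$ and symbol $\xi\eta^ja^{n-1}$. These symbols are again free generators. The first two cases recover results of [Del, Hi2].

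*Case $N=2\cdot3^k$.* For $0\le i<N/6$, let $\sigma_{n,i}$ be the depth-one element with class-4 part $\xi^4\eta^ia^{n-1}$, and with $c_{-1}=0$ if $n=1$. The remaining generator is $\tau=x_{-1}$.

We claim that $\sigma_{n,i}$ has type $i$ and symbol $\xi^4\eta^ia^{n-1}$. By (11), its class-0 part vanishes modulo 3 if $n\ge2$, and has order at least $3i$ if $n=1$. For $(n,i)=(1,0)$, we subtract a multiple of $x_1$ to make this order positive. This changes no bracket, because $x_1$ is central for $\{\,,\}$.

By (11) with $q=2$, the odd part is obtained from the even part by applying $\xi^{N/2}(2_*^{-1}-1)$. So the odd part has order at least $i$, and the class-3 part has order greater than $i$. By (1), the class-1 part is obtained from the class-4 part by applying $\xi^{N/2}((-2)_*^{-1}-1)$. This operator raises the order by Lemma 3: we have $-2\equiv1-3^k\pmod 6$, and $(1-3^k)_*$ is the identity on even letters modulo 3. The claim follows.

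By (13), $\{\tau,\cdot\}$ preserves types and acts on symbols by $d_\tau$. For $u$ of class 4, put $y(u)=x(u)+x(u+\varepsilon)$. Then
$$d_\tau y(u)=0,\qquad d_\tau^{\,j}x(u)=(-\operatorname{ad}y(u))^jx(u).$$
So the symbol of $\{\tau,\cdot\}^j\sigma_{n,i}$ has degree one in the letters $x$ and degree $j$ in the letters $y$.

These symbols are linearly independent. Indeed, keep the words that end in an $x$-letter, and apply $\xi\mapsto1$, $a\mapsto0$ to each $y$-letter. This recovers $\pm\xi^4\eta^ia^{n-1}$.

By Lazard elimination, linearly independent elements of degree one in the letters $x$ freely generate a Lie algebra. Hence the elements $\{\tau,\cdot\}^j\sigma_{n,i}$ freely generate a Lie algebra. By Lazard elimination again, so do $\tau$ and the $\sigma_{n,i}$. ∎

## 8. Proofs of the theorems

By Proposition 1, Proposition 5 and (12),
$$\lambda_n\le\dim\mathfrak m_n\le\dim\mathfrak g_n\le\lambda_n .$$
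Thus $\operatorname{Lie}U\cong\mathfrak m=\mathfrak g$. In particular, the action of the motivic Galois group is faithful. So the path torsor generates the Tannakian category, and Theorem B follows.

Let $\mathcal Z$ be the quotient of $\mathcal O(\Pi)$ by the double shuffle relations and the equations (C). If $N=2^k$, use only the doubling weighting. We have surjections
$$\mathcal Z\to\mathcal H,\qquad\mathcal Z/(\varpi)\to\mathcal O(\mathsf M).$$

The connected graded algebra $\mathcal Z/(\varpi)$ has tangent space $\mathfrak g$ at the origin. So it is a quotient of a polynomial algebra with $\dim\mathfrak g_n$ generators in weight $n$. The algebra $\mathcal O(\mathsf M)$ is a polynomial algebra with the same numbers of generators. Hence $\mathcal Z/(\varpi)=\mathcal O(\mathsf M)$, which is Theorem A(1).

Suppose that $\mathcal Z\to\mathcal H$ has a nonzero kernel, and let $z$ be a nonzero homogeneous element of the kernel of least weight. It vanishes in $\mathcal O(\mathsf M)$, so $z=\varpi z'$ with $z'$ of lower weight. The image of $\varpi$ in the domain $\mathcal H$ is nonzero, because its period is nonzero. So $z'$ is in the kernel, a contradiction. This proves A(2). Only the doubling weighting was used when $N=2^k$, which proves A(3). ∎
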